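# On Cartan's theorem with counting functions truncated at level one

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $q$ hyperplanes in general position in $\mathbb P^n$, Cartan's theorem bounds $(q-n-1)T_f(r)$ by counting functions truncated at level $n$. Conjecturally level one suffices outside a proper Zariski-closed subset, but at level one Cartan's theorem gives only the coefficient $(q-n-1)/n$. This paper proves the level-one inequality with the asymptotically optimal coefficient $q-n^2\sqrt{2q}$. It holds for every arrangement in general position, with an exceptional set independent of the curve, and it extends to smooth projective varieties. As applications, we prove the Green–Griffiths–Lang conjecture for smooth complete intersections of diagonal hypersurfaces of any one degree $e\ge2$ in large codimension, and a height inequality for their algebraic points over function fields. The proof applies McQuillan's "tautological inequality" to the first nonvanishing polar of a symmetric differential. No information about base loci is needed.

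---

Cartan's Second Main Theorem [Ca] counts each intersection of a holomorphic curve with a hyperplane up to $n$ times. We recall it together with Nochka's extension to degenerate curves ([No]; see also [N-W, Ch. 4]).

**Theorem 0.1** (Cartan, Nochka). *Let $H_1,\dots,H_q$ be hyperplanes in general position in $\mathbb P^n$. Let $f\colon\mathbb C\to\mathbb P^n$ be a holomorphic curve whose image lies in no $H_j$ and spans a linear subspace of dimension $\ell\ge1$. Then*
$$(q-2n+\ell-1)\,T_f(r)\le_{\rm exc}\sum_{j=1}^qN^{(\ell)}_f(H_j,r)+o(T_f(r)).$$

Here $N^{(\ell)}$ is the counting function truncated at level $\ell$, and $\le_{\rm exc}$ allows an exceptional set of radii of finite measure.

For $\ell=n$ this implies
$$\sum_{j=1}^qN^{(1)}_f(H_j,r)\ge_{\rm exc}\Bigl(\frac{q-n-1}{n}-o(1)\Bigr)T_f(r).\tag{0.1.1}$$
Under linear nondegeneracy alone, the denominator $n$ cannot be improved: take the $H_j$ to be osculating hyperplanes of a rational normal curve, and let $f$ map into that curve. The truncated form of Griffiths' conjecture predicts that the denominator disappears for curves outside a proper Zariski-closed subset. This is the analytic counterpart of Vojta's general $abc$ conjecture [V 1], [V 4].

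Level-one theorems are known for curves in abelian and semi-abelian varieties, by K. Yamanoi [Y] and by J. Noguchi, J. Winkelmann, and Yamanoi [N-W-Y]. They are also known for general hypersurfaces of large degree [H-V-X], [B-D]. J. Duval and D. T. Huynh [D-H] treated lines in $\mathbb P^2$ when $f$ clusters on an algebraic curve. Huynh and D.-V. Vu [H-V] treated divisors that are very general with respect to a given $f$. For an arbitrary arrangement and an arbitrary Zariski-dense curve, we know of no published improvement on the leading term $q/n$ of (0.1.1).

Our main result gives the conjectured leading term.

**Theorem 0.2.** *Let $n\ge2$, and let $H_1,\dots,H_q$ be hyperplanes in general position in $\mathbb P^n$. There is a proper Zariski-closed subset $Z\subset\mathbb P^n$ such that every non-constant holomorphic curve $f\colon\mathbb C\to\mathbb P^n$ with image not in $Z$ satisfies*
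$$\sum_{j=1}^q\Bigl(T_f(r)-N^{(1)}_f(H_j,r)\Bigr)^2\le_{\rm exc}2n^4\,T_f(r)^2.\tag{0.2.1}$$
*In particular,*
$$\sum_{j=1}^qN^{(1)}_f(H_j,r)\ge_{\rm exc}\bigl(q-n^2\sqrt{2q}\bigr)\,T_f(r).\tag{0.2.2}$$

Thus there is a defect relation at level one. If $f$ is Zariski dense and $\Theta_f(H)=1-\limsup_{r\to\infty} N_f^{(1)}(H,r)/T_f(r)$, then $\sum\Theta_f(H)^2\le2n^4$ for every family of hyperplanes in general position.

The theorem extends to arbitrary smooth projective varieties.

**Theorem 0.3.** *Let $X$ be a smooth complex projective variety of dimension $n\ge2$, and let $\mathcal L$ be a very ample line sheaf on $X$. There is a constant $C=C(X,\mathcal L)$ with the following property. For any smooth divisors $D_1,\dots,D_q\in|\mathcal L|$ whose sum has normal crossings, there is a proper Zariski-closed subset $Z\subset X$ such that*
$$\sum_{j=1}^q\Bigl(T_{\mathcal L,f}(r)-N^{(1)}_f(D_j,r)\Bigr)^2\le_{\rm exc}C\,T_{\mathcal L,f}(r)^2$$
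*for every non-constant holomorphic curve $f\colon\mathbb C\to X$ with image not in $Z$.*

By a *generalized Fermat variety* of dimension $n$ and exponent $e\ge2$ in $\mathbb P^{q-1}$ we mean a variety
$$Y\colon\quad\sum_{j=1}^qa_{ij}w_j^e=0\qquad(1\le i\le q-n-1),$$
where all maximal minors of $(a_{ij})$ are nonzero. Such a variety is smooth, and it is simply connected if $n\ge2$.

**Corollary 0.4.**

*(a) In the situation of Theorem 0.3 assume $q>4C$, or in that of Theorem 0.2 assume $q\ge2n^4$. Then one proper Zariski-closed subset contains all non-constant holomorphic curves that have no simple intersection with any of the $q$ divisors.*

*(b) Let $Y\subset\mathbb P^{q-1}$ be a generalized Fermat variety of dimension $n\ge2$ and any exponent $e\ge2$, with $q\ge2n^4$. Then one proper Zariski-closed subset of $Y$ contains all non-constant holomorphic curves $\mathbb C\to Y$.*

Part (a) is Campana's orbifold version of the Green–Griffiths–Lang conjecture (see [C-D-R]) for these pairs, with all multiplicities equal to two. In part (b), Theorem 0.1 gives degeneracy only when $e>n$. L. Darondeau and E. Rousseau [D-R] proved hyperbolicity for $e\ge2n+2$ and $q\ge\binom{n+2}2$, under a further genericity condition.

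Part (b) has a diophantine counterpart, in which the coefficients need not be constant. Let $K$ be the function field of a complex curve. For an algebraic point $P$, let $h(P)$ be its normalized height. Let $d(P)=(2g-2)/[K(P):K]$, where $g$ is the genus of $K(P)$.

**Theorem 0.5.** *For each $n\ge2$ there is a number $q_0(n)$ with the following property. Let $Y\subset\mathbb P^{q-1}_K$ be a generalized Fermat variety over $K$ of dimension $n$ and exponent $e\ge2$, with $q\ge q_0(n)$. Then*
$$e\,h(P)\le(n+1)^2\,d(P)+O(1)$$
*for all $P\in Y(\overline K)$ outside a proper Zariski-closed subset of $Y$.*

These results fall short of the full conjecture, which has $n+1+\epsilon$ in place of $n^2\sqrt{2q}$ in (0.2.2). They improve on (0.1.1) only when $q$ is large in terms of $n$. (An announcement of Vojta's arithmetic conjectures, without available proofs, is reported in [G-H-X, §1]. Nothing here depends on it.)

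The closest earlier work uses a symmetric differential $\omega$ for which the given divisors are integral. P. Vojta [V 2] did this for Büchi's surfaces. N. Garcia-Fritz [GF] proved level-one inequalities for algebraic curves on surfaces carrying a suitable $\omega$, by analyzing the integral curves of $\omega$. The main obstacle in this approach is that $f^*\omega$ may vanish identically. The new point here is that one may then differentiate $\omega$ along the fibers of the tangent bundle, as often as necessary, and still retain its zeroes at the points where $f$ is tangent to the divisors.

The other ideas have precedents. Differentiation of jet differentials by vector fields is central to Y.-T. Siu's work [S]. Tangency is treated as a condition of codimension two in [Y] and [N-W-Y]. Lemma 2.2 is a known form of Bertini's theorem, used for example in [E-K-L].

Section 1 explains the idea in the plane. Section 2 proves the key statement on polars, and Section 3 combines it with McQuillan's inequality. Section 4 constructs the symmetric differentials. Section 5 bounds the number of tangencies, and Section 6 deduces Theorems 0.2 and 0.3 and Corollary 0.4. Section 7 proves Theorem 0.5.

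Notation follows [V 3]. In particular, $\mathbb P(\mathcal E)$ parametrizes rank-one quotients, and normal crossings divisors are reduced. We take $r\ge1$, and write
$$N^{\tan}_f(D,r)=N^{(2)}_f(D,r)-N^{(1)}_f(D,r).$$
This counts once each point at which $f^*D$ has multiplicity at least two. The Euclidean norm on $\mathbb R^q$ is denoted $\|\cdot\|$.

## §1. Motivation from the Dual Curve

This section is not used in the proofs.

Let $f\colon\mathbb C\to\mathbb P^2$ be Zariski dense. Its associated curve $f\wedge f'$ is the dual curve, whose height is at most $(2+o(1))T_f(r)$ outside an exceptional set of radii. When $f$ is tangent to $H_j$, the dual curve passes through the point $H_j$ of the dual plane. These $q$ points lie on an algebraic curve of degree at most $\sqrt{2q}$. By biduality the dual curve is also Zariski dense, so the First Main Theorem bounds the number of tangencies by $O(\sqrt q)\,T_f(r)$.

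In $\mathbb P^n$, the lines contained in $H_j$ again form a subvariety of codimension two in the Grassmannian. Hence all $q$ of these subvarieties lie on a hypersurface of degree $O(\sqrt q)$. For $n\ge3$, however, the associated curve of a Zariski-dense curve may lie on that hypersurface. Legendrian curves in $\mathbb P^3$ illustrate this kind of degeneracy.

In that case $f$ solves a first-order differential equation which is also solved by every curve inside $H_j$. At a point of tangency, uniqueness of solutions fails. One therefore expects the separant, the derivative of the equation with respect to the velocity, to vanish there. For instance, $(y')^2-4y=0$ has the solutions $y=0$ and $y=t^2$. Its separant $2y'$ vanishes where they touch, but does not vanish identically on the second solution.

The separant can thus take the place of the equation. The next section carries this out when the equation has arbitrary multiplicity along the curve.

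## §2. Polars of a Symmetric Differential

*Throughout this section, $X$ is a smooth complex projective variety of dimension $n\ge2$, $\mathcal L$ is a line sheaf on $X$, and $\omega$ is a nonzero global section of $S^m\Omega_X\otimes\mathcal L$.*

Choose local coordinates $x_1,\dots,x_n$ and a trivialization of $\mathcal L$, and put $\xi_i=dx_i$. Then $\omega$ becomes a function $P(x,\xi)$ on the tangent bundle $TX$, which is a homogeneous polynomial of degree $m$ in $\xi$.

**Definition 2.1.** A smooth divisor $D$ in an open subset of $X$ is **integral of order $b$** for $\omega$ if $P$ vanishes to order at least $b$ along $TD\subset TX$. If $D$ is given by $x_1=0$, this means $P\in(x_1,\xi_1)^b$.

The **polars** $P_k$ of $P$ are defined by
$$P(x,\xi+\eta)=\sum_{k=0}^mP_k(x,\xi,\eta),$$
where $P_k$ is homogeneous of degree $k$ in $\eta$.

The polars do not depend on the coordinates, since the transition maps of $TX$ are linear on fibers. If $\mathcal A$ is a line sheaf and $v$ is a global section of $T_X\otimes\mathcal A$, then $P_k(x,\xi,v(x))$ therefore defines a global section
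$$\omega_{k,v}\in H^0\bigl(X,\,S^{m-k}\Omega_X\otimes\mathcal L\otimes\mathcal A^{k}\bigr).$$

For $p\in TX$, let $\mu(p)$ be the order of vanishing of $P$ at $p$. Let $\nu(p)$ be the order of vanishing at $p$ of the restriction of $P$ to the fiber through $p$. Then $\mu(p)$ is finite, and $\mu(p)\le\nu(p)\le\infty$.

**Lemma 2.2.** *There is a proper Zariski-closed subset $Z_\omega\subset X$ such that $\mu=\nu$ at all points of $TX$ lying over $X\setminus Z_\omega$.*

*Proof.* Both functions are upper semicontinuous in the Zariski topology and take finitely many values. Hence the set $\{\mu<\nu\}$ is constructible. Suppose that its image in $X$ is dense. Then it contains a smooth locally closed subvariety $V$ which dominates $X$ and on which $\nu$ has a constant value $k$. This value is finite because $\omega\ne0$.

By generic smoothness, $V\to X$ has a holomorphic section $\sigma$ over some small open set. For each $x$ in that set, the polynomial $P(x,\sigma(x)+\eta)$ has no terms of degree less than $k$ in $\eta$. Since $(x,\eta)$ is a local coordinate system on $TX$, it follows that $\mu\ge k$ along $\sigma$. This is a contradiction.

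We may therefore take $Z_\omega$ to be the closure of the image of $\{\mu<\nu\}$. $\square$

In the next lemma a dot denotes $d/dt$.

**Lemma 2.3.** *Let $f=(f_1,\dots,f_n)$ be a holomorphic map from a neighborhood of $0\in\mathbb C$ to the coordinate patch, and let $0\le s\le n$. Assume that:*

*(i) for each $j\le s$, the function $f_j$ has a zero of finite order at least two at $t=0$, and $P\in(x_j,\xi_j)^{b_j}$;*

*(ii) $\mu(f(t),\dot f(t))\ge k$ for all small $t\ne0$.*

*Then every coefficient of $P_k(f(t),\dot f(t),\eta)$, regarded as a polynomial in $\eta$, vanishes to order at least $b_1+\dots+b_s$ at $t=0$.*

*Proof.* For $j\le s$ put
$$a_j(t)=\frac{f_j(t)}{\dot f_j(t)},\qquad u_j=x_j-a_j(t)\,\xi_j .$$
By (i), both $a_j$ and $\dot f_j$ are holomorphic near $0$ and vanish at $0$. Write $y=(x_{s+1},\dots,x_n)$ and $y(t)=(f_{s+1}(t),\dots,f_n(t))$.

The functions $(t,u,y,\xi)$ are coordinates on $\mathbb C\times TX$ near $(0,f(0),\dot f(0))$, and the ideals $(x_j,\xi_j)$ and $(u_j,\xi_j)$ coincide. Expand $P$ in powers of $u$. By (i), the coefficient of $u^\alpha$ is divisible by $\xi_j^{(b_j-\alpha_j)^+}$ for each $j\le s$, where $c^+=\max(c,0)$. Hence
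$$P=\sum_{\alpha\in\mathbb N^s}\Bigl(\prod_{j\le s}u_j^{\alpha_j}\,\xi_j^{(b_j-\alpha_j)^+}\Bigr)R_\alpha(t,y,\xi),\tag{2.3.1}$$
with $R_\alpha$ holomorphic on a fixed polydisc around $(0,y(0),\dot f(0))$.

Fix a small $t\ne0$. Then $(u,y,\xi)$ are local coordinates on $TX$, and the point $(f(t),\dot f(t))$ has $u=0$. By (ii), for $|\alpha|\le k$ the coefficient of $u^\alpha$ in (2.3.1) vanishes to order at least $k-|\alpha|$ at $(y(t),\dot f(t))$. At that point $\xi_j=\dot f_j(t)\ne0$ for $j\le s$. Therefore $R_\alpha(t,\cdot,\cdot)$ itself vanishes there to order at least $k-|\alpha|$. In particular,
$$R_\alpha\bigl(t,y(t),\dot f(t)+\eta\bigr)=Q_\alpha(t,\eta)+O\bigl(|\eta|^{k-|\alpha|+1}\bigr),\tag{2.3.2}$$
where $Q_\alpha$ is the Taylor term of degree $k-|\alpha|$ in $\eta$. Its coefficients are constant multiples of derivatives of $R_\alpha$, evaluated along the curve. They are therefore holomorphic at $t=0$.

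Now substitute $x=f(t)$ and $\xi=\dot f(t)+\eta$ in (2.3.1), so that $u_j=-a_j(t)\eta_j$, and take the part of degree $k$ in $\eta$. Terms with $|\alpha|>k$ contribute nothing. In the other terms, by (2.3.2), the factors $u^\alpha$ and $R_\alpha$ together already have order at least $k$. Only the constant terms of the powers of $\dot f_j(t)+\eta_j$ can contribute. Thus
$$P_k\bigl(f(t),\dot f(t),\eta\bigr)=\sum_{|\alpha|\le k}\Bigl(\prod_{j\le s}\bigl(-a_j(t)\eta_j\bigr)^{\alpha_j}\dot f_j(t)^{(b_j-\alpha_j)^+}\Bigr)Q_\alpha(t,\eta).$$
The $j^{\rm th}$ factor of the product vanishes at $t=0$ to order at least $\alpha_j+(b_j-\alpha_j)^+\ge b_j$. $\square$

The bound in this lemma is independent of $k$, which may be much larger than the $b_j$.

**Proposition 2.4.** *Let $D_1,\dots,D_q$ be effective divisors on $X$. Let $U\subseteq X$ be an open set on which each $D_j$ is smooth and integral of order $b_j$ for $\omega$, and on which $\sum D_j$ has normal crossings. Let $\mathcal A$ be a line sheaf such that $T_X\otimes\mathcal A$ is globally generated.*

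*Let $f$ be a non-constant holomorphic map from a connected Riemann surface to $X$, with image not contained in $Z_\omega\cup D_1\cup\dots\cup D_q$. Then there are $k\le m$ and $v\in H^0(X,T_X\otimes\mathcal A)$ such that $f^*\omega_{k,v}\not\equiv0$ and*
$$\operatorname{ord}_z f^*\omega_{k,v}\ \ge\sum_{j\,:\ \operatorname{ord}_zf^*D_j\ge2}b_j\qquad\text{for all }z\in f^{-1}(U).\tag{2.4.1}$$

Here $f^*\omega_{k,v}$ is the pull-back as a differential. It is given locally by $P_k(f,\dot f,v(f))\,dt^{m-k}$.

*Proof.* The set $f^{-1}(Z_\omega)$ is discrete. Outside it, $\nu(f,\dot f)=\mu(f,\dot f)<\infty$. Let $k$ be the least integer such that $P_k(f(t),\dot f(t),\eta)$ is not identically zero in $(t,\eta)$. By homogeneity and analytic continuation, $k$ does not depend on the charts.

We have $\nu(f,\dot f)\ge k$ everywhere. By Lemma 2.2, therefore, $\mu(f,\dot f)\ge k$ outside a discrete set.

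Choose a point at which the $k^{\rm th}$ polar is a nonzero polynomial in $\eta$. Since $T_X\otimes\mathcal A$ is globally generated, there is a section $v$ whose value there is not a zero of this polynomial. Then $f^*\omega_{k,v}\not\equiv0$.

Finally, let $z\in f^{-1}(U)$. Choose coordinates near $f(z)$ in which the divisors occurring in (2.4.1) are $x_1=0,\dots,x_s=0$. Lemma 2.3 gives (2.4.1). $\square$

**Remark 2.5.** The set $Z_\omega$ cannot be omitted. Let $\omega$ be the differential equation of the tangent lines to a conic. Along the lift of the conic one has $\mu=1$ and $\nu=2$, so the conic lies in $Z_\omega$. This is the case $n=2$ of the example following (0.1.1).

## §3. A Variant of McQuillan's Inequality

For a non-constant holomorphic curve $f\colon\mathbb C\to X$, let $f'\colon\mathbb C\to\mathbb P(\Omega_X)$ be its lifting, and let $N_{{\rm Ram},f}(r)$ count the zeroes of its derivative. We write $S_f(r)$ for any term of the form $O(\log^+T(r))+o(\log r)$, where $T$ is a height of $f$ relative to an ample line sheaf. Since $T(r)\gg\log r$, we have $S_f(r)=o(T(r))$.

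We use the tautological inequality with empty boundary divisor.

**Theorem 3.1** (McQuillan [McQ]; see [V 3, Thm. 1.2]). *If $X$ is smooth and projective and $f\colon\mathbb C\to X$ is non-constant, then*
$$T_{\mathcal O(1),f'}(r)+N_{{\rm Ram},f}(r)\le_{\rm exc}S_f(r).$$

The following consequence does not assume that $f^*\omega\not\equiv0$.

**Theorem 3.2.** *Let $X$, $\mathcal L$, and $\omega$ be as in Section 2. Let $D_1,\dots,D_q$ be smooth divisors whose sum has normal crossings, with $D_j$ integral of order $b_j$ for $\omega$. Assume that $\mathcal A$ and $T_X\otimes\mathcal A$ are globally generated. Then every non-constant $f\colon\mathbb C\to X$ with image not in $Z_\omega\cup\bigcup D_j$ satisfies*
$$\sum_{j=1}^qb_j\,N^{\tan}_f(D_j,r)\le_{\rm exc}T_{\mathcal L,f}(r)+m\,T_{\mathcal A,f}(r)+S_f(r).$$

*Proof.* Take $k$ and $v$ from Proposition 2.4, with $U=X$. By (2.4.1), the left-hand side is at most the counting function for the zeroes of $f^*\omega_{k,v}$.

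Regard $\omega_{k,v}$ as a section of $\mathcal O(m-k)\otimes\mathcal L\otimes\mathcal A^k$ on $\mathbb P(\Omega_X)$, and let $E$ be its divisor. The image of $f'$ does not lie in $E$, and the counting function in question equals
$$N_{f'}(E,r)+(m-k)N_{{\rm Ram},f}(r).$$
By the First Main Theorem, this is at most
$$(m-k)\bigl(T_{\mathcal O(1),f'}(r)+N_{{\rm Ram},f}(r)\bigr)+T_{\mathcal L,f}(r)+k\,T_{\mathcal A,f}(r)+O(1).$$
Now apply Theorem 3.1, noting that $k\le m$ and that $T_{\mathcal A,f}$ is bounded from below. $\square$

## §4. Symmetric Differentials with Prescribed Integral Divisors

For hyperplanes we work on the Grassmannian of lines, where dimensions can be computed exactly.

**Proposition 4.1.** *Let $n\ge2$, and let $H_1,\dots,H_q$ be hyperplanes in $\mathbb P^n$. Let $m\ge1$ and $b_1,\dots,b_q\ge0$ be integers such that*
$$\binom n2\sum_{j=1}^qb_j(b_j+1)<(m+n)(m+n-1).\tag{4.1.1}$$
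*Then there is a nonzero $\omega\in H^0(\mathbb P^n,S^m\Omega_{\mathbb P^n}\otimes\mathcal O(2m))$ for which each $H_j$ is integral of order $b_j$.*

*Proof.* Let $R_m$ be the space of polynomials in $x_0,\dots,x_n,\xi_0,\dots,\xi_n$ that are forms of degree $m$ in the Plücker coordinates $x_i\xi_j-x_j\xi_i$. Setting $\xi_i=dx_i$ embeds $R_m$ in $H^0(S^m\Omega_{\mathbb P^n}\otimes\mathcal O(2m))$; compare [V 3, Cor. 3.8].

As a representation of $GL_{n+1}$, the space $R_m$ is the Schur module $\mathbb S_{(m,m)}$ of the space of linear forms. Weyl's dimension formula (see [F-H]) gives
$$\dim\mathbb S_{(a,c)}(\mathbb C^N)=\frac{a-c+1}{a+1}\binom{a+N-1}{N-1}\binom{c+N-2}{N-2}.$$

Fix $j$, and choose coordinates so that $H_j$ is $x_0=0$. Grade $R_m$ by total degree in $(x_0,\xi_0)$. By the branching rule for $GL_1\times GL_n$, the part $R_{m,i}$ of degree $i$ is isomorphic to $\mathbb S_{(m,m-i)}(\mathbb C^n)$ for $0\le i\le m$, and is zero otherwise. Hence
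$$\frac{\dim R_{m,i}}{\dim R_m}\le(i+1)\binom{m+n-2}{n-2}\Big/\binom{m+n}{n}=\frac{(i+1)\,n(n-1)}{(m+n)(m+n-1)}.$$

The hyperplane $H_j$ is integral of order $b_j$ for every element of $\bigoplus_{i\ge b_j}R_{m,i}$. This subspace has codimension at most
$$\binom n2\frac{b_j(b_j+1)}{(m+n)(m+n-1)}\,\dim R_m .$$
By (4.1.1), the intersection of these $q$ subspaces is nonzero. $\square$

The general case is stated so as to apply also in Section 7.

**Proposition 4.2.** *Let $X$ be a smooth complex projective variety of dimension at least two, and let $\mathcal L$ be very ample. Let $\mathcal E$ be a vector sheaf of rank at least two such that $\mathcal E\otimes\mathcal L^2$ is globally generated. There is a constant $c=c(X,\mathcal L,\mathcal E)\ge1$ with the following property.*

*Let $K\supseteq\mathbb C$ be a field, and let $D_1,\dots,D_q\in|\mathcal L_K|$ be smooth divisors on $X_K$. For each $j$ let $\mathcal L^{-1}|_{D_j}\hookrightarrow\mathcal E|_{D_j}$ be a subbundle, and let $\Sigma_j\subset\mathbb P(\mathcal E_K)$ be the projective bundle of the quotient. Let $m\ge1$ and $b_j\ge0$ be integers with $m\ge c\,\|(b_1,\dots,b_q)\|$. Then some nonzero section of $\mathcal O(m)\otimes\mathcal L^{3m}$ on $\mathbb P(\mathcal E_K)$ vanishes to order at least $b_j$ along $\Sigma_j$ for all $j$.*

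*Proof.* The conditions are linear, so we may assume that $K$ is algebraically closed. Put $\rho=\dim\mathbb P(\mathcal E)$ and $\mathcal M=\mathcal O(1)\otimes\mathcal L^3$. Then $\mathcal M\otimes\mathcal L^{-1}$ is globally generated and $\mathcal M$ is very ample. In particular,
$$h^0(\mathcal M^m)\ge\binom{m+\rho}{\rho}>\frac{m^\rho}{\rho!}.\tag{4.2.1}$$

Fix $j$, write $\Sigma=\Sigma_j$, and let $\mathcal I$ be its ideal sheaf. Then $\Sigma$ is smooth of codimension two. Its conormal sheaf has a filtration with quotients $\mathcal L^{-1}$ and $\mathcal L^{-1}\otimes\mathcal O(-1)$. Hence $\mathcal M^m\otimes\mathcal I^i/\mathcal I^{i+1}$ has a filtration whose $i+1$ quotients are
$$\bigl(\mathcal M^m\otimes\mathcal L^{-i}\otimes\mathcal O(-a)\bigr)\big|_\Sigma=\bigl(\mathcal M^{m-a}\otimes\mathcal L^{3a-i}\bigr)\big|_\Sigma,\qquad0\le a\le i.$$
Let $i<b_j$, so that $a\le m$. We have $3a-i\le2a$, and both $\mathcal L$ and $\mathcal M\otimes\mathcal L^{-1}$ are globally generated. Each quotient therefore embeds in $\mathcal M^{m+a}|_\Sigma$, hence in $\mathcal M^{2m}|_\Sigma$.

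The $\mathcal M$-degree $\Delta$ of $\Sigma$ is an intersection number depending only on $X$, $\mathcal L$, and $\mathcal E$. A very ample sheaf $\mathcal N$ on a projective variety of dimension $d$ satisfies $h^0(\mathcal N)\le(\mathcal N^d)+d$. Applying this to the components of $\Sigma$ gives
$$h^0(\Sigma,\mathcal M^{2m})\le\Delta\bigl((2m)^{\rho-2}+\rho-2\bigr)\le c'm^{\rho-2},$$
where $c'$ depends only on $X$, $\mathcal L$, and $\mathcal E$.

The total number of linear conditions is thus at most
$$c'm^{\rho-2}\sum_j\frac{b_j(b_j+1)}2\le c'm^{\rho-2}\sum_jb_j^2 .$$
By (4.2.1), it suffices to take $c^2=\max(1,\rho!\,c')$. $\square$

In particular, take $K=\mathbb C$ and $\mathcal E=\Omega_X$, with the conormal sheaves of the $D_j$ as subbundles. The sheaf $\Omega_X\otimes\mathcal L^2$ is globally generated because $\mathcal L$ is very ample, and $\Sigma_j=\mathbb P(\Omega_{D_j})$. We obtain a nonzero $\omega\in H^0(X,S^m\Omega_X\otimes\mathcal L^{3m})$ for which each $D_j$ is integral of order $b_j$.

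## §5. Main Step of the Proof

**Proposition 5.1.** *Let $X$ and $\mathcal L$ be as in Theorem 0.3. There is a constant $\gamma=\gamma(X,\mathcal L)$ with the following property. For all $D_1,\dots,D_q$ as in that theorem, there is a proper Zariski-closed subset $Z\supseteq\bigcup D_j$ such that*
$$\Bigl(\sum_{j=1}^qN^{\tan}_f(D_j,r)^2\Bigr)^{1/2}\le_{\rm exc}\gamma\,T_{\mathcal L,f}(r)$$
*for every non-constant $f\colon\mathbb C\to X$ with image not in $Z$. If $(X,\mathcal L)=(\mathbb P^n,\mathcal O(1))$, then $\gamma$ may be any number greater than*
$$\gamma_n:=\sqrt{2n(n-1)}.$$

*Proof.* Write $T=T_{\mathcal L,f}(r)$ and $\tau_j=N^{\tan}_f(D_j,r)$, and let $\tau=(\tau_1,\dots,\tau_q)$. Fix a real number $B>\sqrt q$, and consider the finitely many vectors $b\in\mathbb N^q$ with $\|b\|\le B$. For each of them we choose a differential $\omega_b$, for which $D_j$ is integral of order $b_j$, as follows.

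For hyperplanes, put $m=\bigl\lceil\binom n2^{1/2}(B+\sqrt q)\bigr\rceil$. Since $\sum b_j(b_j+1)\le(B+\sqrt q)^2$, Proposition 4.1 provides $\omega_b$. We may take $\mathcal A=\mathcal O$ in Theorem 3.2. Put $M=2m$.

In general, put $m=\lceil cB\rceil$ and use Proposition 4.2. Take $\mathcal A=\mathcal L^a$, where $a\ge0$ is chosen so that $T_X\otimes\mathcal L^a$ is globally generated. Put $M=(3+a)m$.

Let $Z$ be the union of the $D_j$ and of all the $Z_{\omega_b}$. If the image of $f$ is not in $Z$, then Theorem 3.2 gives
$$\sum_jb_j\tau_j\le_{\rm exc}MT+o(T)\tag{5.1.1}$$
for all these $b$ simultaneously.

For a given $r$ with $\tau\ne0$, take $b_j=\lfloor B\tau_j/\|\tau\|\rfloor$. Then $\|b\|\le B$ and
$$\sum_jb_j\tau_j\ge B\|\tau\|-\sum_j\tau_j\ge(B-\sqrt q)\|\tau\|.$$
Together with (5.1.1), this shows that
$$\|\tau\|\le_{\rm exc}\frac M{B-\sqrt q}\,T+o(T).$$

For hyperplanes, $M/(B-\sqrt q)$ tends to $2\binom n2^{1/2}=\gamma_n$ as $B\to\infty$. In general, the choice $B=2\sqrt q$ makes this ratio at most $(3+a)(2c+1)$. We may then take $\gamma=(3+a)(2c+1)+1$. $\square$

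**Remark 5.2.** Special arrangements admit better bounds. Suppose that the $H_j$, regarded as points of the dual projective space, lie on a curve of degree $d$. The Chow form of that curve is an element of $R_d$ for which every $H_j$ is integral of order one. Theorem 3.2 then bounds $\sum_j\tau_j$ by $2d\,T_f(r)+S_f(r)$, independently of $q$. For $n=d=2$ this is the configuration studied in [V 2] and [GF].

## §6. Conclusion of the Proof

We keep the notation $T$ and $\tau$. For $\ell\ge1$, let $\sigma^{(\ell)}\in\mathbb R^q$ be the vector with components $T-N^{(\ell)}_f(D_j,r)$. These components are bounded from below, by the First Main Theorem. Also
$$0\le N^{(\ell)}_f(D_j,r)-N_f^{(1)}(D_j,r)\le(\ell-1)\tau_j .$$
Therefore
$$\|\sigma^{(1)}\|\le\sum_j\sigma_j^{(\ell)}+(\ell-1)\|\tau\|+O(1).\tag{6.1}$$

*Proof of Theorem 0.2.* Since $\gamma_n<\sqrt2\,(n-\tfrac12)$ and $n\ge2$, we have
$$n+1+(n-1)\gamma_n<\sqrt2\,n^2+n+1-\frac{3n-1}{\sqrt2}<\sqrt2\,n^2 .$$
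Choose $\gamma>\gamma_n$ with $n+1+(n-1)\gamma<\sqrt2\,n^2$, and take $Z$ from Proposition 5.1.

Let $\ell$ be the dimension of the linear span of the image of $f$. By Theorem 0.1, $\sum_j\sigma_j^{(\ell)}\le_{\rm exc}(2n-\ell+1)T+o(T)$. Since $\gamma>1$ and $\ell\le n$, (6.1) gives
$$\begin{aligned}\|\sigma^{(1)}\|&\le_{\rm exc}\bigl(2n-\ell+1+(\ell-1)\gamma\bigr)T+o(T)\\&\le\bigl(n+1+(n-1)\gamma\bigr)T+o(T).\end{aligned}$$
This proves (0.2.1), and (0.2.2) follows by the Cauchy–Schwarz inequality. $\square$

*Proof of Theorem 0.3.* Take $\gamma$ and $Z$ from Proposition 5.1. Embed $X$ in $\mathbb P^N$ by $|\mathcal L|$, and let $\ell\le N$ be the dimension of the linear span of the image of $f$. Each $D_j$ determines a hyperplane in that span, with Weil function $\lambda_j$.

Let $W$ be the Wronskian of a reduced representation of $f$ as a curve in $\mathbb P^\ell$. Cartan's theorem for arbitrary hyperplanes [V 3, Thm. 0.2] implies
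$$\int_0^{2\pi}\max_j\lambda_j\bigl(f(re^{\sqrt{-1}\theta})\bigr)\frac{d\theta}{2\pi}+N_W(r)\le_{\rm exc}(\ell+1)T+S_f(r).$$

No point of $X$ lies on more than $n$ of the $D_j$. Hence $\sum_j\lambda_j\le n\max_j\lambda_j+O(1)$ along $f$. Moreover $\operatorname{ord}_zW\ge\operatorname{ord}_zf^*D_j-\ell$ for every $j$, so
$$\sum_j\bigl(\operatorname{ord}_zf^*D_j-\ell\bigr)^+\le n\operatorname{ord}_zW .$$
The First Main Theorem now gives $\sum_j\sigma^{(\ell)}_j\le_{\rm exc}n(N+1)T+o(T)$. By (6.1), the theorem holds with
$$C=\bigl(n(N+1)+(N-1)\gamma+1\bigr)^2.\qquad\square$$

*Proof of Corollary 0.4.* (a) Suppose that $f$ has no simple intersections with the divisors and that its image is not in $Z$.

In the situation of Theorem 0.3 we have $N^{(1)}_f(D_j,r)\le T/2+O(1)$ for all $j$. The theorem then forces $q\le4C$.

For hyperplanes we have $N^{(\ell)}_f(H_j,r)\le\ell\tau_j$. Theorem 0.1 and Proposition 5.1 then give
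$$q\le2n-\ell+1+\ell\gamma\sqrt q\le n+1+n\gamma\sqrt q.\tag{6.2}$$
If $q\ge2n^4$, then $\sqrt q-n\gamma_n>n/\sqrt2$, and so $q-n\gamma_n\sqrt q>n^3>n+1$. This contradicts (6.2), provided that $Z$ was chosen for a value of $\gamma$ close enough to $\gamma_n$.

(b) The map $\pi(w)=[w_1^e:\dots:w_q^e]$ is a finite morphism from $Y$ onto a linear subspace $\mathbb P^n\subset\mathbb P^{q-1}$. By the condition on minors, the coordinate hyperplanes cut out hyperplanes $H_1,\dots,H_q$ in general position on this subspace.

If $g\colon\mathbb C\to Y$ is non-constant, then so is $\pi\circ g$. Either its image lies in some $H_j$, or all of its intersection multiplicities with the $H_j$ are divisible by $e$. By (a), the image of $g$ lies in $\pi^{-1}(Z)$. $\square$

## §7. A Diophantine Application

Proposition 2.4 applies to the total space of a family, so it also handles hyperplanes with non-constant coefficients. In place of Theorem 0.1 we use the following result.

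**Theorem 7.1** (Brownawell–Masser [B-M]). *Let $C$ be a smooth complex projective curve of genus $g$, and let $S\subset C$ be a finite set. Let $u_0,\dots,u_{n+1}$ be rational functions on $C$ without zeroes or poles outside $S$. Assume that their sum vanishes and that no nonempty proper subsum vanishes. Then the map $[u_0:\dots:u_{n+1}]$ has degree at most*
$$\binom{n+1}2\bigl(\#S+\max(0,2g-2)\bigr).$$

*Proof of Theorem 0.5.* Write $K=\mathbb C(B)$, with $B$ smooth and projective. Define $\pi\colon Y\to\mathbb P^n_K$ and $H_1,\dots,H_q$ as in the proof of Corollary 0.4(b). Let $L_j$ be the linear form on $\mathbb P^n_K$ given by the $j^{\rm th}$ coordinate of $\mathbb P^{q-1}$.

For each set $J$ of $n+2$ indices there is a relation
$$\sum_{j\in J}c_{J,j}L_j=0,\qquad c_{J,j}\in K^\times.\tag{7.2}$$
By general position, each nonempty proper subsum is a nonzero linear form. Choose a dense open subset $B^\circ\subseteq B$ on which the coefficients of the $L_j$ are regular, the $c_{J,j}$ are units, and the determinant of any $n+1$ of the $L_j$ is a unit.

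Let $X=\mathbb P^n\times B$, and let $D_j$ be the closure of $H_j$ in $X$. On $U=\mathbb P^n\times B^\circ$ these divisors are smooth and their sum has normal crossings.

The restriction of $\Omega_{X/\mathbb C}$ to the generic fiber is $(\Omega_{\mathbb P^n}\oplus\mathcal O)_K$. Apply Proposition 4.2 on $\mathbb P^n$ with $\mathcal E=\Omega_{\mathbb P^n}\oplus\mathcal O$, with the conormal sheaves of the $D_j$ as subbundles, and with all $b_j=1$. We may take $m=\lceil c\sqrt q\rceil$, where $c$ depends only on $n$. After clearing denominators we obtain a line sheaf $\mathcal N$ on $B$ and a nonzero section
$$\omega\in H^0\bigl(X,\ S^m\Omega_{X/\mathbb C}\otimes(\mathcal O(3m)\boxtimes\mathcal N)\bigr)$$
for which each $D_j\cap U$ is integral of order one. For $\mathcal A$ we may take the pull-back of a line sheaf of large degree on $B$.

Let $Z\subset\mathbb P^n_K$ be the union of the generic fiber of $Z_\omega$ and the hyperplanes defined by the nonempty proper subsums in (7.2). These hyperplanes include the $H_j$.

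Let $P\in Y(\overline K)$ lie outside $\pi^{-1}(Z)$. Let $\phi\colon C\to B$ be the covering corresponding to $K(P)$, let $\delta$ be its degree, and put $\chi=\max(0,2g(C)-2)$. The point $\pi(P)$ gives a map $f\colon C\to\mathbb P^n$ of degree
$$H:=\deg f^*\mathcal O(1)=\delta\,e\,h(P).$$
Put $F=(f,\phi)\colon C\to X$. Below, implied constants are independent of $P$.

Over $B^\circ$, every multiplicity of $F^*D_j$ is divisible by $e$. Indeed, at each such point some $L_i(f)$ is a unit in a reduced representation of $f$, and $L_j(f)/L_i(f)=(w_j/w_i)^e$.

Let $t_j$ be the number of points of $F^{-1}(D_j\cap U)$. Proposition 2.4 gives a nonzero section $F^*\omega_{k,v}$ with at least $\sum_j t_j$ zeroes. Taking degrees,
$$\sum_{j=1}^qt_j\le3mH+m\chi+O(\delta).\tag{7.3}$$

Let $J$ consist of $n+2$ indices for which $t_j$ is smallest. Evaluate (7.2) at $f$ and divide by one of its terms. The resulting functions satisfy the hypotheses of Theorem 7.1, with $\#S\le\sum_{j\in J}t_j+O(\delta)$. The map they define has degree $H+O(\delta)$, since it is obtained from $f$ by a fixed injective $K$-linear map. Together with (7.3), this gives
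$$H\le\binom{n+1}2\Bigl(\frac{n+2}q\,(3mH+m\chi)+\chi\Bigr)+O(\delta).$$

Since $m=\lceil c\sqrt q\rceil$, there is a number $q_0(n)$ such that $\binom{n+1}2\cdot3(n+2)m/q\le\frac12$ for all $q\ge q_0(n)$. For such $q$,
$$H\le\bigl(n(n+1)+\tfrac13\bigr)\chi+O(\delta)\le(n+1)^2\chi+O(\delta).$$
Dividing by $\delta$ and using $\chi/\delta\le d(P)+2$ proves the theorem. $\square$
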